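# Global regularity for the Navier–Stokes equations in a rapidly rotating ellipsoid with no-slip walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in any ellipsoid, with the no-slip boundary condition, every smooth initial velocity produces a global smooth solution of the three-dimensional Navier–Stokes–Coriolis equations once the rotation is fast enough. No smallness, symmetry or preparation of the data is assumed. We also prove that in every smooth bounded container, arbitrarily large time-periodic forces produce smooth periodic flows under fast rotation.

## 1. Introduction

Let $D\subset\mathbb R^3$ be a smooth bounded domain with boundary $\Gamma$. We study
$$
\partial_tu+u\cdot\nabla u+\Omega\,e_3\times u+\nabla p=\Delta u+f,\qquad \operatorname{div}u=0,\qquad u|_\Gamma=0. \tag{1}
$$

### Previous results

Fast rotation is known to give global regularity for large data when there are no walls.

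- On tori this is the theorem of Babin, Mahalov and Nicolaenko [1]; see also Kishimoto and Yoneda [2].
- In $\mathbb R^3$ it is due to Chemin, Desjardins, Gallagher and Grenier [3], with quantitative versions in [4, 5]. Gallay and Roussier-Michon [6] treat a vertically periodic layer.
- Large steady and time-periodic forces in $\mathbb R^3$ are treated in [7] and [5].

Mahalov and Nicolaenko [8] extended the averaging method of [1] to cylinders, to my knowledge with slip-type boundary conditions.

With no-slip walls, the known results are of other kinds. They include local well-posedness (see [9]) and convergence of weak solutions in the presence of Ekman layers, over flat walls [3, 10, 11] or topography [12]. On a closed curved wall the Ekman layer degenerates along curves, the *critical latitudes*. Rax [13] analyses a linear steady model of this degeneracy. Jézéquel and Wang [14] treat a related linear two-dimensional problem by complex deformation.

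As far as I know, the large-data regularity theorem has been open in every bounded no-slip container, including the ball.

### New results

**Theorem A.** Let $D$ be an ellipsoid, with any semi-axes and any orientation. There are $m\in\mathbb N$ and $\delta,\Omega_0>0$, depending only on $D$, with the following property. Suppose that $\Omega\ge\Omega_0$ and that $u_0\in H^m(D)\cap H_0^1(D)$ is divergence free with
$$\|u_0\|_{H^m}\le\Omega^{\delta}.$$
Then (1), with $f=0$ and $u(0)=u_0$, has a global solution $u\in C_b([0,\infty);H^1_0)$, smooth on $(0,\infty)\times\overline D$. Every Leray–Hopf solution with datum $u_0$ equals $u$.

**Theorem B.** Let $D$ be any smooth bounded domain. There are $c,C,\Omega_0>0$ with the following property. Suppose that $\Omega\ge\Omega_0$ and that $f=\sum_kf_ke^{i\tau_kt}$ is real, with $\tau_k\in\mathbb R$ and
$$\sum_k\|f_k\|_{H^{-1}}\le c\,\Omega^{1/4}(\log\Omega)^{-1/2}.$$
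Then (1) has a real solution $u=\sum_\tau u_\tau e^{i\tau t}$, where $\tau$ ranges over the group generated by the $\tau_k$, and $\sum\|\nabla u_\tau\|_{L^2}\le C\sum\|f_k\|_{H^{-1}}$. In particular, for large $\Omega$ every smooth periodic force admits a smooth solution with the same period.

I do not optimise $m$ or $\delta$. The initial value problem in general containers is not settled here.

### Method

We start from the idea of Dalibard and Saint-Raymond [11]. They treat the boundary layer as a linear operator on boundary data, one time frequency $\mu$ at a time. At resonance, where the Ekman exponent vanishes, they keep a small perturbation in the exponent and obtain a thicker layer.

On their flat wall only $\mu=\pm1$ is resonant. On an ellipsoid every $\mu\in[-1,1]$ is resonant, at the points where the normal $n$ satisfies $n_3=\pm\mu$. We use a hierarchy of thickened layers, with a different perturbation at each dyadic scale.

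The proof has two parts. In any container, a helicity identity shows that the nonlinear term is only logarithmically supercritical for the energy of a time-harmonic flow (Section 3). In an ellipsoid, the boundary layer operator gains a small power of $\Omega$ for the linear flow (Sections 4–6), which beats the logarithm. No small-divisor condition is needed.

Several other ideas are borrowed. The transport of helicity by inertial waves is familiar in physics (Moffatt, Davidson). Wiener algebras were used in space by Giga, Inui, Mahalov and Saal, and in time by Eiter and Kyed. Lemma 1 is Malgrange's division argument, and Section 6 adapts Widman's hole-filling method to frequency space.

## 2. Setting

Functions are complex valued. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for $L^2(D)$, add a subscript $\Gamma$ for $L^2(\Gamma)$, and write $\|\cdot\|_p$ for $L^p(D)$. Constants $C$, and those implicit in $\lesssim$, depend only on $D$. Let $n$ be the outward normal and $d=\operatorname{dist}(\cdot,\Gamma)$.

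Let $H\subset L^2$ be the space of divergence-free fields with zero normal trace, and $\mathbb P$ the orthogonal projection onto it. Put $V=H\cap H^1_0$, with norm $\|\nabla\cdot\|$, and $L^4_\sigma=H\cap L^4$. Elements of $H$ are extended by zero, and remain divergence free on $\mathbb R^3$. Let $A$ be the Stokes operator, and define $B(u,v)\in V'$ by
$$\langle B(u,v),h\rangle=-\int(u\cdot\nabla\bar h)\cdot v,\qquad\text{so that}\qquad\|B(u,v)\|_{V'}\le\big\||u||v|\big\|.$$

We use three standard facts.

- Hardy's inequality: $\|h/d\|\lesssim\|\nabla h\|$ for $h\in H^1_0$.
- $\mathbb P$ is bounded on $L^4$, and $(i\tau+A)^{-1}$ has norm at most $C/|\tau|$ on $L^4_\sigma$ [15].
- A solution of (1) in $C(I;V)$ with smooth force is smooth at interior times of $I$, and weak–strong uniqueness holds for it [16]. The skew-symmetric zeroth-order Coriolis term does not affect the proofs.

Put $Jv=e_3\times v$ and $J_\mu=i\mu+J$. The operator $L=\mathbb PJ$ is skew-adjoint on $H$. For $v\in H$ define $p_v$, up to a constant, by
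$$Jv=Lv-\nabla p_v,\qquad \|\nabla p_v\|\le\|v\|.$$
Set
$$\varepsilon=\Omega^{-1/2},\qquad \ell=(\log1/\varepsilon)^{1/2},\qquad\alpha=1/48,$$
and assume $\varepsilon$ is small. In the time variable $s=\Omega t$, equation (1) reads
$$\partial_su+Lu+\varepsilon^2Au+\varepsilon^2B(u,u)=\varepsilon^2f\quad\text{in }V'.$$

For $\mu\in\mathbb R$, the operator $T_\mu=i\mu+L+\varepsilon^2A:V\to V'$ is invertible by Lax–Milgram. Its form is
$$\mathfrak a(v,h)=\langle J_\mu v,h\rangle+\varepsilon^2\langle\nabla v,\nabla h\rangle .$$
By a Neumann series, we can fix $C_0\ge2$ such that
$$\|T_\mu^{-1}\|_{L^4_\sigma\to L^4_\sigma}\lesssim|\mu|^{-1}\qquad(|\mu|\ge C_0).\tag{2}$$

For $r\in V$ and $u\in L^4_\sigma$ define
$$[r]_\mu=\varepsilon^{1/2}\|\nabla r\|+\varepsilon^{-1/2}\sup_{0\ne h\in V}\frac{|\langle J_\mu r,h\rangle|}{\|h\|+\varepsilon\|\nabla h\|},$$
$$\|u\|_{X_\mu}=\inf_{r\in V}\big([r]_\mu+\varepsilon^\alpha\|u-r\|_4\big).$$
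If $r=\varepsilon^2T_\mu^{-1}F$, then $\|\nabla r\|\le\|F\|_{V'}$ and $|\langle J_\mu r,h\rangle|\le2\varepsilon^2\|F\|_{V'}\|\nabla h\|$. The same holds for the adjoint. Hence
$$[\varepsilon^2T_\mu^{-1}F]_\mu+[\varepsilon^2(T_\mu^*)^{-1}F]_\mu\lesssim\varepsilon^{1/2}\|F\|_{V'}.\tag{3}$$

## 3. The nonlinear term in an arbitrary container

**Lemma 1.** Let $|\mu|\le C_0$ and $v\in H$. Suppose $|\langle J_\mu v,\operatorname{curl}\Psi\rangle|\le M\|\Psi\|_{C^2(\overline D)}$ for all smooth $\Psi$. Then $\|v\|_{H^{-5}(\mathbb R^3)}\lesssim M$.

*Proof.* On $\mathbb R^3$ put $G=\operatorname{curl}J_\mu v=i\mu\operatorname{curl}v-\partial_3v$. Then $(i\mu\operatorname{curl}+\partial_3)G=(\mu^2\Delta-\partial_3^2)v$. Testing with exponentials gives
$$|(\xi_3^2-\mu^2\xi\cdot\xi)\,\hat v(\xi)|\lesssim M(1+|\xi|)^3\qquad(\xi\in\mathbb C^3,\ |\operatorname{Im}\xi|\le1).$$
If $F$ is entire and $P$ is a monic quadratic, then $|F(0)|\le\max_{|z|=1}|PF|$. This is the maximum principle for $z^2\overline{P(1/\bar z)}F(z)$.

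For real $\xi$, apply this on the line $\xi+ze_1$ or on $\xi+ze_3$. The leading coefficients are $-\mu^2$ and $1-\mu^2$, and one of them has modulus at least $1/2$. Thus $|\hat v(\xi)|\lesssim M(1+|\xi|)^3$, which suffices. ∎

**Lemma 2.** Let $r\in V$.

(a) If $|\mu|\le C_0$, then $\|r\|_{H^{-5}(\mathbb R^3)}\lesssim[r]_\mu$.

(b) For all $\mu$, $\|r\|_4\lesssim\varepsilon^{\alpha-1/2}[r]_\mu$.

(c) If $\operatorname{dist}(\mu,\{\pm1\})\ge1/3$, then $\big\||r||h|\big\|\lesssim\ell\,[r]_\mu\|\nabla h\|$ for all $h\in H^1_0$.

*Proof.* Normalise $[r]_\mu=1$, so that $\|\nabla r\|\le\varepsilon^{-1/2}$.

(a) Put $G=\operatorname{curl}J_\mu r$, so $|G|\lesssim|\nabla r|$. Take a cutoff $\zeta$ at scale $\varepsilon$, equal to $0$ for $d\le\varepsilon$ and to $1$ for $d\ge2\varepsilon$. For smooth $\Psi$,
$$\langle G,\Psi\rangle=\langle G,(1-\zeta)\Psi\rangle+\langle J_\mu r,\operatorname{curl}(\zeta\Psi)\rangle .$$
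Since $\operatorname{curl}(\zeta\Psi)\in V$, the definition of $[r]_\mu$ gives
$$|\langle G,\Psi\rangle|\lesssim\varepsilon^{-1/2}\|\Psi\|_{L^2(D\cap\{d<2\varepsilon\})}+\varepsilon^{1/2}\|\nabla\Psi\|+\varepsilon^{3/2}\|\nabla^2\Psi\|.\tag{4}$$
The right side is $\lesssim\|\Psi\|_{C^2}$, so Lemma 1 applies.

(b) For $|\mu|\le4/3$, use (a) and
$$\|r\|_4\lesssim\|r\|_{H^{3/4}}\le\|r\|_{H^{-5}}^{1/24}\|r\|_{H^1}^{23/24}.$$
For $|\mu|\ge4/3$ we have $\frac13\|r\|^2\le|\langle J_\mu r,r\rangle|\le\varepsilon^{1/2}\|r\|+\varepsilon$. Therefore
$$\|r\|\lesssim\varepsilon^{1/2},\tag{5}$$
and $\|r\|_4\lesssim\|r\|^{1/4}\|\nabla r\|^{3/4}\lesssim\varepsilon^{-1/4}$.

(c) We first prove
$$\sup_z\int_{\mathbb R^2}|r(x_h,z)|^2\,dx_h\lesssim1.\tag{6}$$
For $|\mu|\ge4/3$ this follows from (5), since the left side is at most $2\|r\|\|\nabla r\|$.

Let $|\mu|\le2/3$. Put $v=\rho*r$, where $\rho$ is an even mollifier at scale $\varepsilon$. Let $\vartheta(x_3)$ rise linearly from $0$ to $1$ on $[z,z+\varepsilon]$ and be constant on either side. Put $M^2=\int\vartheta'|v|^2$. Integration by parts on $\mathbb R^3$ gives
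$$\operatorname{Re}\int-\partial_3v\cdot\vartheta\bar v=\tfrac12M^2,\qquad 2i\operatorname{Im}\int\operatorname{curl}v\cdot\vartheta\bar v=\int\vartheta'\,v\cdot J\bar v .$$
Hence $\Psi=\rho*(\vartheta v)$ satisfies
$$\operatorname{Re}\langle G,\Psi\rangle\ge\tfrac12(1-|\mu|)M^2\ge M^2/6.$$
By Hardy's inequality, $\|\Psi\|_{L^2(d<2\varepsilon)}\lesssim\varepsilon\|\nabla r\|\le\varepsilon^{1/2}$. Also
$$\|\nabla\Psi\|+\varepsilon\|\nabla^2\Psi\|\lesssim\|\nabla(\vartheta v)\|_{L^2(\mathbb R^3)}\lesssim\varepsilon^{-1/2}(1+M).$$
So (4) gives $M^2\lesssim1+M$. Finally $\|r-v\|_{L^2(\mathbb R^3)}\lesssim\varepsilon\|\nabla r\|$, and so
$$\int|r(x_h,z)|^2dx_h\lesssim\varepsilon^{-1}\int_{z<x_3<z+\varepsilon}|r|^2+\varepsilon\|\nabla r\|^2\lesssim M^2+1.$$
This proves (6).

Now split $h=h_<+h_>$ by a smooth horizontal Fourier cutoff at $|\xi_h|\sim1/\varepsilon$. Cauchy–Schwarz in $\xi_h$ gives $\|h_<\|_{L^2_zL^\infty_{x_h}}\lesssim\ell\|\nabla h\|$, and (6) then bounds $|r||h_<|$. Interpolation between $L^2$ and $L^6$ gives $\|h_>\|_3\lesssim\varepsilon^{1/2}\|\nabla h\|$, while $\|r\|_6\lesssim\varepsilon^{-1/2}$. This bounds $|r||h_>|$. ∎

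By (b), for fixed $\varepsilon$ the norms $X_\mu$ are equivalent to the $L^4$ norm, uniformly in $\mu$. They depend continuously on $\mu$.

**Proposition 3.** If $\mu=\mu_1+\mu_2$, then
$$[\varepsilon^2T_\mu^{-1}B(u_1,u_2)]_\mu\lesssim\ell\,\|u_1\|_{X_{\mu_1}}\|u_2\|_{X_{\mu_2}}.$$

*Proof.* It suffices to treat $u_j=r_j+g_j$ with $[r_j]_{\mu_j}\le1$ and $\|g_j\|_4\le\varepsilon^{-\alpha}$. By Hölder's inequality and Lemma 2(b), each term containing a $g_j$ has $V'$ norm $\lesssim\varepsilon^{-1/2}$. These terms are handled by (3).

It remains to treat $F=B(r_1,r_2)$. The three numbers $\mu_1,\mu_2,\mu_1+\mu_2$ cannot all lie at distance less than $1/3$ from $\{\pm1\}$. So Lemma 2(c) applies at one of them. If it applies at $\mu_1$ or $\mu_2$, then $\|F\|_{V'}\lesssim\ell\varepsilon^{-1/2}$, and (3) concludes.

Otherwise it applies at $\mu$. Put $w=\varepsilon^2T_\mu^{-1}F$ and $w^*=\varepsilon^2(T_\mu^*)^{-1}Aw$. By (3), $[w^*]_\mu\lesssim\varepsilon^{1/2}\|\nabla w\|$. Therefore
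$$\|\nabla w\|^2=\langle F,w^*\rangle=\int(r_1\cdot\nabla r_2)\cdot\overline{w^*}\lesssim\ell\,[w^*]_\mu\|\nabla r_1\|\|\nabla r_2\|\lesssim\ell\varepsilon^{-1/2}\|\nabla w\|.$$
Thus $\varepsilon^{1/2}\|\nabla w\|\lesssim\ell$. For $h\in V$ we also have
$$|\langle F,h\rangle|\le\|r_1\|_6\|\nabla r_2\|\|h\|_3\lesssim\varepsilon^{-3/2}(\|h\|+\varepsilon\|\nabla h\|).$$
Insert both bounds into $\langle J_\mu w,h\rangle=\varepsilon^2\langle F,h\rangle-\varepsilon^2\langle\nabla w,\nabla h\rangle$ to obtain $[w]_\mu\lesssim\ell$. ∎

**Proof of Theorem B.** Index the coefficients by $\mu=\tau/\Omega$. We must solve
$$u_\mu=\varepsilon^2T_\mu^{-1}\Big(f_\mu-\sum_{\mu_1+\mu_2=\mu}B(u_{\mu_1},u_{\mu_2})\Big),\qquad u_{-\mu}=\overline{u_\mu}.$$
Use the norm $\sum\|u_\mu\|_{X_\mu}$ and put $M=\sum\|f_\mu\|_{V'}$. By (3), the source term has norm $\lesssim\varepsilon^{1/2}M$. By Proposition 3, the bilinear map has norm $\lesssim\ell$.

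The contraction principle applies when $\ell\varepsilon^{1/2}M$ is small, which is the hypothesis. The same two estimates then give $\sum[u_\mu]_\mu\lesssim\varepsilon^{1/2}M$. Hence $\sum\|\nabla u_\mu\|\lesssim M$ and $u\in C_b(\mathbb R;V)$. ∎

## 4. The boundary layer operator

In Sections 4–6 we assume $|\mu|\le C_0$. For $b$ tangent to $\Gamma$, the tangential part of $J_\mu b$ is $i\Theta b$, where
$$\Theta b=\mu b-in_3\,n\times b .$$
The map $\Theta$ is Hermitian, with eigenvalues $\theta_\pm=\mu\pm n_3$ and smooth eigenprojections $\pi_\pm=\frac12(1\mp i\,n\times)$.

A *profile* is a smooth field $b(y,Z)$, with $y\in\Gamma$ and $Z\ge0$, tangent to $\Gamma$ at $y$. Given $\Lambda\ge2$, call it *tame* if its derivatives of order at most $10$ are bounded by $C\Lambda^Ce^{-Z/(C\Lambda^C)}$. Its flux and residual are
$$Q_b=\int_0^\infty b\,dZ,\qquad \operatorname{res}b=\|Z(i\Theta-\partial_Z^2)b\|_{L^2(\Gamma\times\mathbb R_+)}.$$

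**Lemma 4.** To each tame profile one can associate, linearly, a smooth field $\mathcal Bb\in H$ with $\mathcal Bb|_\Gamma=b(\cdot,0)$ and
$$\|\mathcal Bb\|_p\lesssim\varepsilon^{1/p}\Lambda^C\quad(1\le p\le\infty),\qquad\varepsilon^{1/2}\|\nabla\mathcal Bb\|\lesssim\|\partial_Zb\|_{L^2}+\varepsilon\Lambda^C.\tag{7}$$
For all $h\in V$,
$$\big|\mathfrak a(\mathcal Bb,h)+\varepsilon\langle Q_b,\nabla_\Gamma p_h\rangle_\Gamma\big|\lesssim\varepsilon^{3/2}(\operatorname{res}b+\varepsilon\Lambda^C)\|\nabla h\|.\tag{8}$$
Moreover $|\langle Q_b,\nabla_\Gamma p_h\rangle_\Gamma|\lesssim\Lambda^C\|h\|$ for all $h\in H$. If $Q_b=0$, then $\|d\,\mathcal Bb\|\lesssim\varepsilon^{3/2}\Lambda^C$.

*Proof.* Extend boundary fields to be constant along normals, fix a collar cutoff $\zeta$, and set $Z=d/\varepsilon$. Call $c(x,d/\varepsilon)$ a *layer term* if $c$ is supported in the collar and obeys the tame bound together with its first derivatives. A layer term has $L^p$ norm $\lesssim\varepsilon^{1/p}\Lambda^C$. It also satisfies $\|dc\|+\varepsilon^2\|\nabla c\|\lesssim\varepsilon^{3/2}\Lambda^C$. By Hardy's inequality,
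$$|\langle c,h\rangle|+|\mathfrak a(c,h)|\lesssim\varepsilon^{3/2}\Lambda^C\|\nabla h\|\qquad(h\in V).\tag{9}$$

Put $\psi=\varepsilon\zeta\big(\int_Z^\infty b\big)\times n$. Then $\operatorname{curl}\psi$ equals $\zeta b$ plus $\varepsilon$ times a layer term, and its normal trace is $-\varepsilon\operatorname{div}_\Gamma Q_b$. Let $q$ be harmonic with $\partial_nq=\operatorname{div}_\Gamma Q_b$, so that $\|\nabla q\|_{C^4}\lesssim\Lambda^C$. The trace of $\operatorname{curl}\psi+\varepsilon\nabla q$ is $b(\cdot,0)+\varepsilon g$ with $g$ tangent. Define
$$\mathcal Bb=\operatorname{curl}\big(\psi+\varepsilon^2\zeta Ze^{-Z}g\times n\big)+\varepsilon\nabla q .$$
The added curl has trace $-\varepsilon g$. So $\mathcal Bb$ has the required trace, and
$$\mathcal Bb=\zeta b+\varepsilon\nabla q+\varepsilon c$$
with $c$ a layer term. This gives (7) and the last assertion.

For $h\in H$,
$$\langle J_\mu\nabla q,h\rangle=\langle\nabla q,\nabla p_h\rangle=-\langle Q_b,\nabla_\Gamma p_h\rangle_\Gamma .$$
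This gives the bound on the pairing, and the flux term in (8). The viscous contribution of $\varepsilon\nabla q$ is $O(\varepsilon^3\Lambda^C\|\nabla h\|)$.

Finally, up to $\varepsilon$ times a layer term,
$$(J_\mu-\varepsilon^2\Delta)(\zeta b)=\zeta(i\Theta-\partial_Z^2)b+\nabla\Big(\varepsilon\zeta\int_Z^\infty n\cdot Jb\Big).$$
The gradient is orthogonal to $h$. By Hardy's inequality, the first term contributes $O(\varepsilon^{3/2}\operatorname{res}b\,\|\nabla h\|)$. Together with (9), this proves (8). ∎

## 5. Harmonic analysis on an ellipsoid

From now on $D$ is the image of the unit ball under an invertible linear map $\mathsf M$.

### 5.1 Polynomial structure

We use the following published fact: *in an ellipsoid, $\mathbb P$ maps polynomial vector fields of degree at most $k$ to polynomial fields of degree at most $k$* ([17]; see [18, §2.2] for a short proof).

Let $E_k$ be the space of polynomial fields of degree at most $k$ that are orthogonal to those of lower degree. Since $\mathbb P$ is self-adjoint and $J$ is a constant matrix, both preserve $E_k$. Put $H_l=H\cap E_{l-1}$. Then $H=\bigoplus_lH_l$, each $H_l$ is $L$-invariant, and $\dim H_l\lesssim l^2$. By Markov's inequality, any fixed $C^k$ norm of a polynomial of degree $l$ is at most $Cl^C$ times its $L^2$ norm.

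If $v\in H_l$, then $p_v\circ\mathsf M$ restricts on the unit sphere to a constant plus a spherical harmonic of degree $l$. To see this, note that $\nabla p_v\in E_{l-1}$, so $p_v$ has degree at most $l$. If $Y$ is a homogeneous harmonic polynomial of degree $1\le k<l$, then
$$0=\int_D\nabla p_v\cdot\mathsf M(\nabla Y)(\mathsf M^{-1}x)\,dx=k|\det\mathsf M|\int_{\mathbb S^2}(p_v\circ\mathsf M)\,Y .$$

Let $SO(3)$ act on $\Gamma$ by $gx:=\mathsf Mg\mathsf M^{-1}x$. Identify tangent fields with 1-forms, and let $U_g$ be pull-back by $g^{-1}$. This representation commutes with $\nabla_\Gamma$. It is unitary for the equivalent inner product coming from the round sphere.

Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We use two families of cutoffs.

- On $H$, the operator $\Pi_j$ multiplies $H_l$ by $\chi(2^{-j}l)$.
- On tangent fields, $S_j$ multiplies the spin-$l$ component by $\chi(2^{-j}l)$. We put $P_j=S_j-S_{j-1}$.

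They are related by
$$\nabla_\Gamma p_{\Pi_jv}=S_j\nabla_\Gamma p_v,\qquad S_{j+1}\big((\Pi_{j'}v)|_\Gamma\big)=(\Pi_{j'}v)|_\Gamma\quad(j'\le j).\tag{10}$$
The first identity follows from the description of $p_v$. The second holds because a 1-form with polynomial coefficients of degree at most $l-1$ contains only spins at most $l$.

Let $|g|\in[0,\pi]$ be the rotation angle. By the character formula, $S_j=\int\Phi_j(g)U_g\,dg$, where
$$\Phi_j(g)=\sum_l\chi(2^{-j}l)(2l+1)\frac{\sin((l+\frac12)|g|)}{\sin(|g|/2)},\qquad\int\Phi_j=1.$$
Poisson summation gives the standard bound, valid for every $M$:
$$|\Phi_j|+2^{-j}|\nabla\Phi_j|\le C_M2^{3j}(1+2^j|g|)^{-M}.\tag{11}$$

### 5.2 Weights adapted to the critical latitudes

Assume $\mu\ne\pm1$, and put
$$a=\min(1,|1-\mu^2|^{1/2}),\qquad\eta_j=a2^{-j},$$
$$\omega_j=\max(|\Theta|,\eta_j),\qquad\kappa_j=(\eta_j+i\Theta)^{1/2}.$$
The last two are matrices, defined eigenvalue by eigenvalue. The matrix $\kappa_j$ is the perturbed Ekman exponent. On each eigenspace, $\operatorname{Re}\kappa_j\asymp|\kappa_j|\asymp\omega_j^{1/2}$.

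**Lemma 5.** Suppose $2^{j_0}\ge10a^{-6}$ and $j\ge j_0$. The following estimates hold for tangent fields $y$, with constants independent of $\mu$ and of all indices.

(a) $\displaystyle\sum_{j_0<j\le K}\|\omega_j^{-3/4}P_jy\|_\Gamma^2\lesssim\|\omega_K^{-3/4}y\|_\Gamma^2$.

(b) If $S_{j+1}y=y$, then $\|\omega_j^{1/4}y\|_\Gamma\lesssim\|\omega_j^{-3/4}\Theta y\|_\Gamma$.

(c) If $S_{j+1}y=y$ and $j\le j'\le k$, then
$$\|\omega_{j'}^{3/4}(1-S_{k-1}^*)\kappa_{j'}^{-1}y\|_\Gamma\lesssim2^{j'-k}\|\omega_j^{1/4}y\|_\Gamma .$$

*Proof.* **A commutator estimate.** Let $R_g$ be either $U_g$ or $U_{g^{-1}}^*$. In both cases
$$R_gy(x)=\mathsf T(g,x)\,y(x'),\qquad x'=g^{-1}x,$$
with $\mathsf T$ smooth and $\mathsf T(1,x)=I$. Let $F$ be one of $\omega_j^{\pm3/4}$, $\omega_j^{1/4}$, $\omega_j^{3/4}\kappa_j^{-1}$. Put $t=2^j|g|$ and $\sigma_j=(\eta_j\omega_j^{-1})^{1/10}\le1$. We claim that
$$|(FR_g-R_gF)y|(x)\lesssim t(1+t)^C|\sigma_jFy|(x').\tag{12}$$
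Expand the commutator as
$$\sum_{\nu,\nu'=\pm}\big(F_\nu(x)-F_{\nu'}(x')\big)\,\pi_\nu(x)\mathsf T\pi_{\nu'}(x')\,y(x').$$

Consider a term with $\nu=\nu'$. Write $\theta=\theta_\nu$ and $\omega=\max(|\theta|,\eta_j)$. We have
$$|\nabla_\Gamma\theta|\lesssim(1-n_3^2)^{1/2}\lesssim a+|\theta|^{1/2},\qquad 2^{-2j}\le\eta_j.$$
So for any two points $z,z'$ on a shortest path from $x$ to $x'$, Taylor's formula gives
$$|\theta(z)-\theta(z')|\lesssim t(1+t)\big(\eta_j\omega(z)\big)^{1/2}.$$
Thus $\omega$ varies along the path by at most a factor $C(1+t)^2$. Since $|dF_\nu/d\theta|\lesssim|F_\nu|/\omega$, this term obeys (12).

Consider a term with $\nu\ne\nu'$. Then $|\pi_\nu(x)\mathsf T\pi_{\nu'}(x')|\lesssim|g|$ and $|F_\nu(x)|\lesssim\eta_j^{-3/4}|F_{\nu'}(x')|$. From $2^j\ge a^{-6}$ we get $2^{-j}\le\eta_j^{6/7}$. Hence $|g|\eta_j^{-3/4}\le t\eta_j^{1/10}\lesssim t\sigma_j$, and (12) follows.

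**Thin sets.** Let $\mathcal Z_k=\{x\in\Gamma:\min_\pm|\theta_\pm|\le\eta_k\}$ for $k\ge j_0$. Note that $\eta_k\le a^2/10$. If $|\mu|>1$, this set is empty. If $|\mu|<1$, then $1-n_3^2\ge a^2/2$ on it. The Gauss map, which is a diffeomorphism, then sends it to two bands of width $\lesssim2^{-k}$ around circles. So $\mathcal Z_k$ has area $\lesssim2^{-k}\rho$ in any disc of radius $\rho\ge2^{-k}$.

On scalar functions, define
$$\mathcal K_jf(x)=\int2^{3j}(1+2^j|g|)^{-10}f(g^{-1}x)\,dg.$$
Its kernel on $\Gamma$ is $\lesssim2^{2j}(1+2^j|x-x'|)^{-9}$. Schur's test gives, in operator norm on $L^2(\Gamma)$,
$$\|1_{\mathcal Z_k}\mathcal K_j\|+\|\mathcal K_j1_{\mathcal Z_k}\|\lesssim2^{-(k-j)/2}\qquad(k\ge j).\tag{13}$$

**Proof of (a).** Put $W_j=\omega_j^{-3/4}$, which increases with $j$. Write
$$W_jP_jy=(W_jP_j-P_jW_j)y+P_jW_Ky-\sum_{k=j}^{K-1}P_j(W_{k+1}-W_k)y .$$
By (11) and (12), the first term has norm $\lesssim\|\sigma_jW_jy\|_\Gamma$. On each eigenspace, $\sum_{j\le K}\sigma_j^2W_j^2\lesssim W_K^2$, because the sums over $\eta_j\le|\theta|$ and over $\eta_j>|\theta|$ are both geometric.

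The second term is square summable by almost orthogonality of the $P_j$.

In the third term, $W_{k+1}-W_k$ is supported in $\mathcal Z_k$. Apply (13), Young's inequality for sequences, and $\sum_k(W_{k+1}-W_k)^2\le W_K^2$.

**Proof of (b).** By (11) and (12), $|\omega_j^{1/4}y|\lesssim\mathcal K_j|\omega_j^{1/4}y|$. By (13), for a large fixed integer $M$, the set $\mathcal Z_{j+M}$ carries at most half of $\|\omega_j^{1/4}y\|_\Gamma^2$. Outside that set, $\omega_j\le2^M|\Theta|$.

**Proof of (c).** Put $\beta=\|\omega_j^{1/4}y\|_\Gamma$, $R=U_{g^{-1}}^*$, $W=\omega_{j'}^{3/4}$, $F=W\kappa_{j'}^{-1}$ and $t=2^{j'}|g|$. Then $|F|\lesssim\omega_j^{1/4}$, and
$$W(1-R)\kappa_{j'}^{-1}y=F(1-R)y+(FR-RF)y-(WR-RW)\kappa_{j'}^{-1}y.$$
By (12), the last two terms have norm $\lesssim t(1+t)^C\beta$. For the first term, note that
$$\|(R-U_g)y\|_\Gamma\lesssim|g|\eta_j^{-1/4}\beta\le t\beta,$$
$$(1-U_g)y=\int\big(\Phi_{j+1}(g')-\Phi_{j+1}(g^{-1}g')\big)U_{g'}y\,dg'.$$
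By (11) and (12), $\|\omega_j^{1/4}(1-U_g)y\|_\Gamma\lesssim t(1+t)^C\beta$. So the whole expression has norm $\lesssim t(1+t)^C\beta$. Integrating against $\Phi_{k-1}(g)\,dg$ gives (c). ∎

## 6. The linear estimate

**Proposition 6.** There is $\delta_0>0$ with the following property. Let $\varphi\in H_N$ with $\|\varphi\|=1$, let $|\mu|\le C_0$ with $\mu\ne\pm1$, and let $w\in V$ solve
$$T_\mu w=(i\mu+L+\varepsilon)\varphi .$$
Then $\|w\|_{X_\mu}\lesssim N^Ca^{-1}\varepsilon^{\delta_0}$.

*Proof.* Note that $N\ge2$, since $H$ contains no nonzero constant field.

**Step 1: a bound without gain.** For a polynomial $v\in H$, let $b_v=-(1-Z)e^{-Z}v|_\Gamma$. This profile has zero flux, and $v+\mathcal Bb_v\in V$.

Put $r=w-\varphi-\mathcal Bb_\varphi$. Lemma 4 with $\Lambda=N$ gives
$$\mathfrak a(r,h)=\varepsilon\langle\varphi,h\rangle+O(\varepsilon^{3/2}N^C\|\nabla h\|)\qquad(h\in V).$$
Hence $[r]_\mu\lesssim\varepsilon^{1/2}\|\nabla r\|+N^C$. Lemma 2(a) gives $|\langle\varphi,r\rangle|\lesssim N^C[r]_\mu$, so taking $h=r$ yields $\varepsilon\|\nabla r\|^2\lesssim N^C[r]_\mu$. Therefore $[r]_\mu\lesssim N^C$, and
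$$\|w\|_{X_\mu}+\varepsilon^{1/2}\|\nabla w\|+\|w\|_{H^{-5}(\mathbb R^3)}\lesssim N^C.\tag{14}$$

Let $j_0$ be the least integer with $2^{j_0}\ge10Na^{-6}$. Take $\Lambda=2^K\asymp\varepsilon^{-c}$. Only finitely many factors $\Lambda^C$ occur below, and their exponents do not depend on $c$. We fix $c>0$ so small that all of them are $\lesssim\varepsilon^{-\alpha/2}$.

We will show that, for some $\delta'>0$,
$$\|w\|_{X_\mu}\lesssim(N/a)^C\varepsilon^{\delta'}.\tag{15}$$
A weighted geometric mean of (14) and (15) then proves the proposition. If $j_0>K$, then (15) follows from (14). So assume $j_0\le K$, which gives $N,a^{-1}\le\Lambda$.

Define $w_{j_0}=\Pi_{j_0}w$ and $w_j=(\Pi_j-\Pi_{j-1})w$ for $j_0<j\le K$. Put
$$\beta_j=\|\omega_j^{1/4}w_j\|_\Gamma,\qquad\gamma_k=\sum_{j=j_0}^k2^{-(k-j)/8}\beta_j .$$
By (14) and Markov's inequality, $\|w_j\|_{C^{10}}+\beta_j\lesssim2^{Cj}$. Hence all profiles used below are tame.

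**Step 2: the polynomial part is almost resonant.** Let $v\in H$ be a polynomial of degree at most $2\Lambda$ with $\|v\|=1$. Test the equation for $w$ with $h=v+\mathcal Bb_v$. By (7) and (14),
$$\langle(i\mu+L)(w-\varphi),h\rangle=\varepsilon\langle\varphi,h\rangle-\varepsilon^2\langle\nabla w,\nabla h\rangle=O(\varepsilon\Lambda^C).$$
The contribution of $\mathcal Bb_v$ to the left side is at most
$$C\|w/d\|\,\|d\,\mathcal Bb_v\|+C\|\varphi\|_\infty\|\mathcal Bb_v\|_1\lesssim\varepsilon\Lambda^C.$$
Therefore
$$\|\Pi_k(i\mu+L)(w-\varphi)\|\lesssim\varepsilon\Lambda^C\qquad(k\le K).\tag{16}$$

For $j>j_0$ we have $(\Pi_j-\Pi_{j-1})\varphi=0$. Since $\nabla p_{w_j}=(i\mu+L)w_j-J_\mu w_j$, estimate (16) gives
$$\nabla_\Gamma p_{w_j}=-i\Theta w_j+O(\varepsilon\Lambda^C)$$
uniformly on $\Gamma$. By (10) and Lemma 5(b),
$$\beta_j\lesssim\|\omega_j^{-3/4}P_j\nabla_\Gamma p_w\|_\Gamma+\varepsilon\Lambda^C\qquad(j_0<j\le K).\tag{17}$$

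**Step 3: the remainder above level $k$ is controlled by $\gamma_k$.** Fix $j_0\le k\le K$. For $j_0\le j\le k$, put $j'=\lfloor(j+k)/2\rfloor$ and $\kappa=\kappa_{j'}$, and define
$$b_j=-e^{-\kappa Z}w_j+\kappa^2Ze^{-\kappa Z}(1-S_{k-1}^*)\kappa^{-1}w_j .$$
This profile has boundary value $-w_j|_\Gamma$ and flux $-S_{k-1}^*\kappa^{-1}w_j$.

Since $i\Theta-\kappa^2=-\eta_{j'}$, integration in $Z$ gives
$$\operatorname{res}b_j\lesssim\eta_{j'}\|\omega_{j'}^{-3/4}w_j\|_\Gamma+\|\omega_{j'}^{3/4}(1-S_{k-1}^*)\kappa^{-1}w_j\|_\Gamma .$$
For the first term use $\eta_{j'}\omega_{j'}^{-3/4}\le2^{-(j'-j)/4}\omega_j^{1/4}$. For the second use Lemma 5(c). We obtain $\operatorname{res}b_j\lesssim2^{-(k-j)/8}\beta_j$.

Thus $b^k=\sum_{j=j_0}^kb_j$ has residual $\lesssim\gamma_k$, and its flux $Q^k$ lies in the range of $S_{k-1}^*$. Put
$$r_k=(1-\Pi_k)w-\mathcal Bb^k\in V,\qquad F_k=(i\mu+L+\varepsilon)\varphi-(i\mu+L)\Pi_kw .$$
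By (8), for $h\in V$,
$$\mathfrak a(r_k,h)=\lambda(h)+O\big(\varepsilon^{3/2}(\gamma_k+\varepsilon^{1/8})\|\nabla h\|\big),\tag{18}$$
where
$$\lambda(h)=\langle F_k,h\rangle+\varepsilon\langle Q^k,\nabla_\Gamma p_h\rangle_\Gamma .$$
By (16) and Lemma 4, $|\lambda(h)|\lesssim\varepsilon\Lambda^C\|h\|$ for all $h\in H$.

The key cancellation is
$$\operatorname{Re}\lambda\big((1-\Pi_k)w\big)=0 .$$
Indeed, $(1-\Pi_k)$ annihilates $H_N$, and $(i\mu+L)\Pi_k(1-\Pi_k)$ is skew-adjoint. So the $F_k$ term has zero real part. The flux term vanishes by (10), because $S_{k-1}(1-S_k)=0$.

It follows that $|\operatorname{Re}\lambda(r_k)|\le|\lambda(\mathcal Bb^k)|\lesssim\varepsilon^{3/2}\Lambda^C$. Take $h=r_k$ in (18) and take real parts, to get $\varepsilon^{1/2}\|\nabla r_k\|\lesssim\gamma_k+\varepsilon^{1/8}$. Using (18) again,
$$[r_k]_\mu\lesssim\gamma_k+\varepsilon^{1/8}.\tag{19}$$

**Step 4: the remainder controls the higher blocks.** Take tangent fields $y_j$ with $\sum\|y_j\|_\Gamma^2\le1$, and put
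$$Q=\sum_{j=k+2}^KP_j^*\omega_j^{-3/4}y_j,\qquad b=\kappa_K^2Ze^{-\kappa_KZ}Q,\qquad h=\mathcal Bb\in V .$$
The profile $b$ has flux $Q$. By integration in $Z$ and the dual form of Lemma 5(a),
$$\operatorname{res}b+\|\partial_Zb\|_{L^2}\lesssim\|\omega_K^{3/4}Q\|_\Gamma\lesssim1.$$
So $\|\nabla h\|\lesssim\varepsilon^{-1/2}$ and $\|h\|\lesssim\varepsilon^{1/2}\Lambda^C$.

Since $J_\mu$ is skew-adjoint,
$$\mathfrak a(h,r_k)=-\overline{\mathfrak a(r_k,h)}+2\varepsilon^2\langle\nabla h,\nabla r_k\rangle .$$
By (18) and (19), this is $O(\varepsilon(\gamma_k+\varepsilon^{1/8}))$. Now apply (8) with test function $r_k$:
$$|\langle Q,\nabla_\Gamma p_{r_k}\rangle_\Gamma|\lesssim\gamma_k+\varepsilon^{1/8}.$$

Replacing $r_k$ by $(1-\Pi_k)w$ changes the left side by $O(\varepsilon^{1/2}\Lambda^C)$. Also $P_j(1-S_k)=P_j$ for $j\ge k+2$. Take the supremum over $(y_j)$, then use (17) and Cauchy–Schwarz:
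$$\sum_{j=k+2}^K\beta_j^2\lesssim\gamma_k^2+\varepsilon^{1/4}\lesssim\sum_{j=j_0}^k2^{-(k-j)/8}\beta_j^2+\varepsilon^{1/4}.\tag{20}$$

**Step 5: hole filling.** Let $M\ge16$ be an integer and put $\Sigma=\sum_{j=j_0}^K2^{j/M}\beta_j^2$. Multiply (20) by $2^{k/M}$ and sum over $j_0\le k\le K$.

The right side is at most $C_1(\Sigma+1)$, with $C_1$ independent of $M$. On the left, for $j\ge j_0+M$, the coefficient of $\beta_j^2$ is at least
$$\sum_{k=j-M}^{j-2}2^{k/M}\ge\tfrac12(M-1)2^{j/M}.$$
Fix $M\ge4C_1+1$. The terms with $j\ge j_0+M$ can then be absorbed on the left. For the others we use $\beta_j\lesssim2^{Cj}$. This gives $\Sigma\lesssim2^{Cj_0}$, and hence
$$\gamma_K\lesssim(N/a)^C\Lambda^{-1/(2M)}.$$

Finally, $w=r_K+(\Pi_Kw+\mathcal Bb^K)$, and the bracket has $L^4$ norm $\lesssim\Lambda^C$. By (19),
$$\|w\|_{X_\mu}\lesssim(N/a)^C\varepsilon^{c/(2M)}+\varepsilon^{1/8}+\varepsilon^{\alpha/2}.$$
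This is (15). ∎

**Corollary 7.** There is $\delta_1>0$ such that, for all $N$ and all $\varphi\in H_N$,
$$\int_{-C_0}^{C_0}\|T_\mu^{-1}\varphi\|_{X_\mu}\,d\mu\lesssim N^C\varepsilon^{\delta_1}\|\varphi\| .$$

*Proof.* Since $\dim H_N\lesssim N^2$, it suffices to treat a unit eigenvector, $L\varphi=-i\mu_0\varphi$. Then $J_{\mu_0}\varphi=-\nabla p_\varphi$, and
$$\|\nabla p_\varphi\|^2=\|J\varphi\|^2-\mu_0^2\le1-\mu_0^2.$$
Lemma 1 gives $1=\langle\varphi,\varphi\rangle\lesssim(1-\mu_0^2)^{1/2}\|\varphi\|_{H^5(D)}$. Hence $1-|\mu_0|\gtrsim N^{-C}$.

With $w$ as in Proposition 6, $T_\mu^{-1}\varphi=w/(i(\mu-\mu_0)+\varepsilon)$. The function $a^{-1}$ is integrable, and it is $\lesssim N^C$ where $|\mu-\mu_0|\le\frac12(1-|\mu_0|)$. So the integral is at most
$$CN^C\varepsilon^{\delta_0}\int_{-C_0}^{C_0}\frac{d\mu}{a\,(|\mu-\mu_0|+\varepsilon)}\lesssim N^C\varepsilon^{\delta_0}\log\frac1\varepsilon .\qquad∎$$

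## 7. Proof of Theorem A

Let $\mathcal W$ be the Banach space of functions
$$u(s)=\int e^{i\mu s}\hat u(\mu)\,d\mu,\qquad \hat u\in L^1(\mathbb R;L^4_\sigma),\qquad\|u\|_{\mathcal W}=\int\|\hat u(\mu)\|_{X_\mu}\,d\mu .$$
Define a bilinear map $\mathcal N$ by
$$\widehat{\mathcal N(u,v)}(\mu)=-\varepsilon^2T_\mu^{-1}\int B\big(\hat u(\mu'),\hat v(\mu-\mu')\big)\,d\mu' .$$
Proposition 3 gives
$$\|\mathcal N(u,v)\|_{\mathcal W}\lesssim\ell\,\|u\|_{\mathcal W}\|v\|_{\mathcal W}.\tag{21}$$

The function $z=\mathcal N(u,v)$ has $\hat z\in L^1(\mathbb R;V)$. So it is continuous in $V$, tends to $0$ at $\pm\infty$, and solves
$$\partial_sz+Lz+\varepsilon^2Az=-\varepsilon^2B(u,v).$$
If $u$ or $v$ vanishes for $s\le0$, then $\|z(s)\|$ is nonincreasing on $(-\infty,0]$. Hence $z$ vanishes there too.

Put $U=e^{-|s|}u_0$ and $\varphi=(1-L)u_0$. Let $v_0$ vanish for $s\le0$ and, for $s>0$, solve
$$\partial_sv_0+Lv_0+\varepsilon^2Av_0=e^{-s}(\varphi-\varepsilon^2Au_0)-\varepsilon^2e^{-2s}B(u_0,u_0).$$
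By the linear energy estimates, $v_0\in C_b(\mathbb R;V)\cap L^2(\mathbb R;V)$, and
$$2\pi\,\hat v_0(\mu)=T_\mu^{-1}\Big(\frac{\varphi-\varepsilon^2Au_0}{1+i\mu}-\frac{\varepsilon^2B(u_0,u_0)}{2+i\mu}\Big).$$

We estimate $\|v_0\|_{\mathcal W}$ in three pieces, taking $m\ge3$.

- On $|\mu|\ge C_0$, use (2) and $\|\cdot\|_{X_\mu}\le\varepsilon^\alpha\|\cdot\|_4$. The integrand decays like $\mu^{-2}$.
- On $|\mu|\le C_0$, use (3) for the two terms carrying the factor $\varepsilon^2$.
- For the remaining term, Jackson's theorem on polynomial approximation shows that the $H_N$ component of $u_0$ has norm $\le C_mN^{-m}\|u_0\|_{H^m}$. The same then holds for $\varphi$. Fix $m$ large enough that the bounds of Corollary 7 are summable in $N$.

Also $\|U\|_{\mathcal W}\le\varepsilon^\alpha\|u_0\|_4$. With $\delta_2=\min(\alpha,\delta_1)$, we obtain
$$\|U\|_{\mathcal W}+\|v_0\|_{\mathcal W}\lesssim\varepsilon^{\delta_2}\big(\|u_0\|_{H^m}+\|u_0\|_{H^m}^2\big).$$

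Set $\delta=\delta_2/8$. If $\|u_0\|_{H^m}\le\Omega^\delta$, the right side is $O(\varepsilon^{\delta_2/2})$, which is $o(1/\ell)$. By (21), for large $\Omega$ the map
$$v\mapsto v_0+\mathcal N(U,v)+\mathcal N(v,U)+\mathcal N(v,v)$$
is a contraction on a small ball of the real elements of $\mathcal W$ that vanish for $s\le0$.

Its fixed point $v$ lies in $C_b(\mathbb R;V)$. By construction, $u=U+v$ solves the rescaled equation for $s>0$, and $u(0)=u_0$. Since $u\in C_b([0,\infty);V)$, it is smooth for positive times and unique among Leray–Hopf solutions. ∎
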